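\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\title{\Large\sf Stable blowup solutions to the inverse mean curvature flow\\ and the optimal blowup speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study closed hypersurfaces in $\R^{n+1}$, $n\geq7$, moving with normal speed $1/H$. We find an open set of initial data, with no symmetry imposed, for which the second fundamental form blows up at one point. We determine the profile and the exact speed of this blowup. The profile is a Hardt--Simon leaf of a quadratic cone, and in $\R^8$ the speed is $(T-t)^{-1/3}$. We also prove that the exponent $1/3$ is the largest possible one among all solutions in $\R^8$ with almost minimizing time slices, a class which contains all outward minimizing solutions.
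\end{abstract}

\tableofcontents

\section{Introduction}
The subject of this paper is the formation of singularities in the inverse mean curvature flow
\begin{equation}\label{imcf}
\begin{cases}
\pa_tF=H^{-1}\nu & \text{on } M\times(0,T),\\
F|_{t=0}=F_0 & \text{on } M.
\end{cases}
\end{equation}
Here $M$ is a closed $n$-manifold and $\Sigma_t=F_t(M)\subset\R^{n+1}$. We write $\nu$ for the outer unit normal, $A$ for the second fundamental form and $H=\tr A>0$. Every smooth initial hypersurface with $H>0$ generates a unique smooth solution on a maximal interval $[0,T)$. If $T<\infty$, then $\inf H=0$, by Smoczyk \cite{Sm} for $n=2$ and by Huisken and Ilmanen \cite{HI2} in general. This criterion does not say what happens to $A$. There are two cases:
\begin{align*}
\limsup_{t\to T}\max_{\Sigma_t}|A|&<\infty\qquad(\text{degeneration}),\\
\limsup_{t\to T}\max_{\Sigma_t}|A|&=\infty\qquad(\text{blowup}).
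\end{align*}

Gerhardt \cite{Ge} and Urbas \cite{Ur} proved that $T=\infty$ for star-shaped data. A thin torus, on the other hand, has $T<\infty$. To get past such singularities, Huisken and Ilmanen \cite{HI1} built a theory of weak solutions. Their level sets are $C^{1,1}$ in low dimensions by the work of Heidusch \cite{He}, while the general theory allows singular points from $\R^8$ on. Harvie \cite{Ha} showed that tori of revolution in $\R^3$ degenerate without blowup, and asked whether the curvature stays bounded at every singularity. We know of no published result on the speed or the stability of a blowup for \eqref{imcf}.

More is known for the mean curvature flow. Vel\'azquez \cite{Ve} constructed solutions which shrink a smooth minimal hypersurface onto the Simons cone, and these were analyzed further by Guo and Sesum \cite{GS} and Stolarski \cite{St}. They are invariant under $O(m)\times O(m)$, and they are obtained by tuning finitely many unstable modes. They come with an infinite sequence of speeds, one for each sufficiently high eigenvalue of a linearized problem.

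Along \eqref{imcf} the mean curvature is bounded, so a blowup should be modeled on a minimal hypersurface. The speed $1/H$ should become a positive Jacobi field on it, so the model should be stable. The natural candidates are the leaves of the foliations of Bombieri, De Giorgi and Giusti \cite{BDG} and Hardt and Simon \cite{HS}. This leads to the question: ``can the collapse of such a leaf survive all small perturbations of the initial data, how fast is it, and can any solution blow up faster?'' We answer the first two parts in every dimension $n\geq7$. We answer the third for $n=7$ and almost minimizing solutions.

\section{Main result}
Let $p,q\geq1$ and $p+q=n-1$. We use the following objects.
\begin{itemize}
\item $U_\pm=\{(x',x'')\in\R^{p+1}\times\R^{q+1}:\ \pm(q|x'|^2-p|x''|^2)>0\}$ and $\bC=\pa U_\pm$. We assume that $\bC$ is area minimizing. This holds if $n\geq8$, or if $n=7$ and $p,q\geq2$.
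\item $\alpha=\frac{n-2}{2}-\sqrt{(\frac{n-2}{2})^2-(n-1)}\in(1,2]$.
\item $S_\pm\subset U_\pm$ is the Hardt--Simon leaf whose distance from $\bC$ at radius $r$ is $(1+o(1))r^{-\alpha}$ as $r\to\infty$. We put $S_\lambda=|\lambda|S_{\operatorname{sign}\lambda}$ and $S_0=\bC$.
\item $\phi$ is the function equal to $\lambda^{1+\alpha}$ on $S_\lambda$, where $\lambda^{1+\alpha}$ means $|\lambda|^\alpha\lambda$.
\end{itemize}
For an embedded solution, $E_t$ is the open region bounded by $\Sigma_t$, and $\cW=\bigcup_{t<T}\Sigma_t$. We say that the solution is \emph{almost minimizing} if there are $K,\sigma,r_0>0$ such that the perimeter satisfies
\begin{equation}\label{am}
P(E_t;B_r(y))\leq P(G;B_r(y))+Kr^{n+\sigma}
\end{equation}
whenever $T/2\leq t<T$, $r\leq r_0$ and $E_t\triangle G\Subset B_r(y)$.

\begin{thm}\label{Thm1}
Let $n\geq7$. There is a nonempty set $\mathcal U$ of smooth closed embedded hypersurfaces with $H>0$, open in the $C^2$ topology, with the following property. For every $\Sigma_0\in\mathcal U$, the solution of \eqref{imcf} stays embedded and $T<\infty$. There is $c_*>0$ such that, after a rigid motion and with $\Lambda(t)=(c_*(T-t))^{\frac1{1+\alpha}}$,
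\begin{enumerate}[\rm(i)]
\item $\Lambda(t)^{-1}\Sigma_t\to S_+$ in $C^2_{\rm loc}$ as $t\to T$,
\item $|A|\leq C(1+|x|^{-1})$ on $\cW$, and $\displaystyle\max_{\Sigma_t}|A|=(1+o(1))\Lambda(t)^{-1}\max_{S_+}|A|$,
\item $H=(1+o(1))c_*^{-1}|\nabla\phi(x)|$ as $x\to0$ in $\cW$,
\item the solution is almost minimizing.
\end{enumerate}
\end{thm}

\begin{thm}\label{Thm2}
Let $n=7$, and let $\Sigma_t$ be an embedded almost minimizing solution with $T<\infty$. Then for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
\max_{\Sigma_t}|A|\leq C_\varepsilon(T-t)^{-\frac13-\varepsilon}.
\]
\end{thm}

\begin{rem}
For $n=7$ we have $\alpha=2$, so the speed in Theorem \ref{Thm1} is $(T-t)^{-1/3}$. By {\rm(iv)}, the exponent in Theorem \ref{Thm2} cannot be lowered. As $n\to\infty$, the exponent $1/(1+\alpha)$ increases to $1/2$.
\end{rem}
\begin{rem}
Since $\mathcal U$ is open, blowup cannot be avoided by a generic choice of initial data in any dimension $n\geq7$. No parameter is tuned in the proof.
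\end{rem}
\begin{rem}\label{Rem3}
A smooth solution which agrees with the weak solution is outward minimizing \cite{HI1}. Outward minimizing solutions satisfy \eqref{am} with $\sigma=1$. Indeed, $\nu$ is a unit field on $\cW$ with divergence $H$. For small $r$ this gives $P(E_t)\leq P(E_t\cap G)+|E_t\setminus G|\sup H$. Add $P(E_t)\leq P(E_t\cup G)$ and use the submodularity of $P$.
\end{rem}

The proof treats two regions:
\begin{enumerate}[(i)]
\item the inner region $|x|\leq r_1$, where $r_1$ is a small constant,
\item the outer region $|x|\geq r_1$.
\end{enumerate}
In the inner region we show that all time slices are close to leaves of one fixed foliation, up to second derivatives. Perturbations of the Jacobi field $|\nabla\phi|^{-1}$ then bound the speed from both sides (Section \ref{sec6}). We extend the upper comparison function to the outer region, which excludes a degeneration before the leaf has collapsed (Section \ref{sec7}). A Harnack inequality on the scale $|x|^{2+2\alpha}\sim T-t$ determines $c_*$ (Section \ref{sec8}). Theorem \ref{Thm2} needs only the lower comparison function (Section \ref{sec9}).

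Several ideas come from earlier work.
\begin{enumerate}
\item Lemma \ref{Lstr} follows the strategy of Edelen and Spolaor \cite{ES}. They prove a power decay for stationary varifolds. For nonzero mean curvature their result allows a different rotation at each scale. We need a single rotation, so we give a proof for smooth hypersurfaces.
\item Lemma \ref{Lcurv} is a variant of the interior estimates of Ecker and Huisken \cite{EH} and Heidusch \cite{He}. Positive solutions of the linearized equation are used to bound the speed in \cite{HI2,CD}.
\item Simons' eigenvalue bound controls how fast minimizers can approach a singular point. This is the mechanism of the generic regularity theory in \cite{CMS}.
\end{enumerate}

\section{Preliminary}\label{sec3}
The proofs of Lemmas \ref{Lcurv}, \ref{Lstr} and \ref{Lal} are given in the Appendix.

\subsection{Evolution equations}
Put $v=1/H$, $\Box=v^{-2}\pa_t-\Delta$ and $J=\Box-|A|^2$. With time derivatives of tensors taken in a moving orthonormal frame, we have (see \cite{HI2})
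\begin{equation}\label{evol}
\begin{gathered}
\Box F=2H\nu,\qquad J\nu=0,\qquad Jv=0,\qquad \pa_td\mu=d\mu,\\
JA=-2HA^2-2v\nabla H\otimes\nabla H\leq0.
\end{gathered}
\end{equation}
We compare $v$ with constants, and $A$ with multiples of $v$ times the metric. The maximum principle gives
\begin{equation}\label{apriori}
H\leq\max_{\Sigma_0}H,\qquad H|A|\leq n\max_{\Sigma_0}H|A|.
\end{equation}
A solution with bounded $v$ extends beyond any finite time \cite[Corollary 2.3]{HI2}.

As long as the solution is embedded, $\overline{E_s}\subset E_t$ for $s<t$. If $0\notin\overline{E_t}$, put $d(t)=\dist(0,\Sigma_t)$ and let $x_t\in\Sigma_t$ be a nearest point. Then
\begin{equation}\label{dist}
\nu(x_t)=-x_t/|x_t|,\qquad d'(t)=-v(x_t)\quad\text{for a.e. }t.
\end{equation}

\subsection{Linearized problem around a minimizing cone}\label{sec32}
Let $\bK=\pa U$ be a nonflat area minimizing cone which is smooth away from $0$. We write $L=\Delta+|A|^2$ for the Jacobi operator of a minimal hypersurface. Let $\mu_1$ and $\varphi_1>0$ be the first eigenvalue and eigenfunction of $-\Delta-|A|^2$ on the link of $\bK$. Then
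\[
L(r^{-\gamma}\varphi_1)=(\gamma^2-(n-2)\gamma-\mu_1)r^{-\gamma-2}\varphi_1.
\]
Let $\alpha(\bK)$ be the smaller root of this polynomial. Simons \cite{Si} proved $\mu_1\leq-(n-1)$. Hence $\alpha(\bK)\geq\alpha=\alpha(\bC)$. We use two facts from \cite[Section 1 and Theorem 2.1]{HS}.
\begin{enumerate}[(H1)]
\item $U$ is foliated by the dilates of a smooth minimizing radial graph $S$. The boundary of a nonempty perimeter minimizer contained in $U$ is $\bK$ or one of these dilates.
\item At infinity $S$ is a graph over $\bK$. Its height has leading term $cr^{-\bar\alpha}\varphi_1$, possibly times $\log r$, where $\bar\alpha\geq\alpha(\bK)$ is a root. By Schauder estimates the expansion can be differentiated.
\end{enumerate}
Let $N$ be the unit normal of the leaves with $s:=-\langle x,N\rangle>0$. On $S$ we have $Ls=0$ and $D_NN=-\nabla\log s$. By (H2), $N$ is $C^1$ on $\overline U\setminus\{0\}$, and $s=o(r^{-\gamma})$ on $S$ for $\gamma<\alpha(\bK)$. We extend $N$ as a $C^1$ unit field of degree $0$ to a conical neighborhood of $\overline U\setminus\{0\}$.

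Let $A_N$ be the symmetric part of the restriction of $DN$ to $N^\perp$. We regard $A$ and $A_N$ as matrices on $\R^{n+1}$, and put
\[
\cL f=\tr_{N^\perp}D^2f+|A_N|^2f,\qquad
\cE=|\nu-N|+|x||A-A_N|+|x|H.
\]
On each leaf, $\cL=L$. For a function $f(x)$, \eqref{evol} gives $Jf=2HD_\nu f-\tr_{\nu^\perp}D^2f-|A|^2f$. Therefore, where $\cE\leq1$,
\begin{equation}\label{JL}
|Jf+\cL f|\leq C\cE\,\big(|D^2f|+|x|^{-1}|Df|+|x|^{-2}|f|\big).
\end{equation}

\begin{lem}\label{Lchi}
For $0<\gamma<\alpha(\bK)$ there is a smooth function $\chi>0$ on $\R^{n+1}\setminus\{0\}$, homogeneous of degree $-\gamma$, such that $\cL\chi\geq|x|^{-\gamma-2}$ in a conical neighborhood of $\overline U\setminus\{0\}$.
\end{lem}
\begin{proof}
Extend $r^{-\gamma}\varphi_1$ to a smooth positive homogeneous function $\chi_0$. By continuity, $\cL\chi_0>0$ near $\bK$, and hence on $S\setminus B_R$ for some $R$.

Choose $k$ with $ks>4\chi_0$ on $S\cap\overline{B_R}$. Choose a smooth bounded domain $D\subset S$ containing this set, with $ks<\chi_0/4$ near $\pa D$. Since $s>0$ on $\overline D$, we can solve $Lf_1=1$ in $D$ with $f_1=0$ on $\pa D$. For small $\tau>0$, the function $f=ks+\tau f_1$ is positive and $Lf>0$. Moreover $f>2\chi_0$ on $S\cap\overline{B_R}$, and $f<\chi_0/2$ near $\pa D$.

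Let $m(a,b)$ be a smooth regularized maximum of $a,b>0$. We take it convex, nondecreasing, homogeneous of degree one, and equal to $\max(a,b)$ unless $\frac12<a/b<2$. Put $\chi=m(f,\chi_0)$ in $D$ and $\chi=\chi_0$ on $S\setminus D$. In $D$ we have $L\chi\geq m_aLf+m_bL\chi_0>0$. Extend $\chi$ homogeneously to $U$, and by $\chi_0$ elsewhere. Finally multiply it by a large constant.
\end{proof}

For the quadratic cone we take $U=U_+$ and $N=-\nabla\phi/|\nabla\phi|$ on all of $\R^{n+1}\setminus\{0\}$. The leaves are $O(p+1)\times O(q+1)$-invariant. By Simon and Solomon \cite[Proposition 2.7]{SS} (see also \cite[Section 2]{ES}), there is $\theta\in(0,1)$ with the following properties.
\begin{enumerate}[(Q1)]
\item The height of $S_\pm$ over $\bC$ is $r^{-\alpha}(1+O(r^{-\theta}))$, and this can be differentiated.
\item If $Lw=0$ and $|w|\leq r^{-\alpha}$ on $\bC\cap B_1$, then
\[
w=c_0r^{-\alpha}+\langle b+{\sf R}x,N\rangle+O(r^{1+\theta})\quad\text{in }B_{1/2},
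\]
with ${\sf R}$ skew-symmetric. All constants are bounded in terms of $\bC$.
\end{enumerate}
Let $h$ be the signed height over $\bC$. By (Q1), after decreasing $\theta$,
\[
\phi=r^\alpha h\,(1+O(|h/r|^\theta)),
\]
and the slope of the leaves is $-\alpha(h/r)(1+O(|h/r|^\theta))$. Both expansions can be differentiated. Hence $\phi$ and $N$ are $C^{1,\theta}$ on $\R^{n+1}\setminus\{0\}$ and smooth off $\bC$.

Put $\delta=|\phi|/|x|^{1+\alpha}$ and
\[
\psi_0=|\nabla\phi|^{-1}=|x|^{-\alpha}(1+e).
\]
This is the normal speed of the foliation. Thus $\cL\psi_0=0$ off $\bC$, and $\psi_0$ is comparable to $|x|^{-\alpha}$. With $\nabla_S$ the derivative along leaves, the expansions give, for $k\leq2$,
\begin{equation}\label{symb}
|x|^k|\nabla_S^ke|\leq C\delta^\theta,\qquad
|x|^k\big(|D^ke|+\delta^{-1}|D^k\delta|\big)\leq C\delta^{-k}.
\end{equation}

\subsection{Local curvature estimates}
The next estimates need no lower bound for $H$.
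\begin{lem}\label{Lcurv}
For $K\geq1$ there are $\epsilon_0,C>0$ with the following property. Let $\sigma\leq1$, $\epsilon\leq\epsilon_0$ and $N_0(x)=b+{\sf B}(x-x_0)$ with $|{\sf B}|\leq K$. Assume that $H\leq K$ and $|\nu-N_0|\leq\epsilon$ on $\Sigma_t\cap B_\sigma(x_0)$ for $t_0\leq t\leq t_1$, and that $x_0\in\Sigma_{t_1}$. Let $\mu$ be the positive part of the maximum of $A(e,e)-\langle{\sf B}e,e\rangle$ over unit tangent vectors $e$. Then
\[
\mu(x_0,t_1)\leq C\Big(\sup_{\Sigma_{t_0}\cap B_\sigma(x_0)}\mu+\sqrt\epsilon+\epsilon/\sigma\Big).
\]
\end{lem}

\begin{lem}\label{Lcor}
Let $\varpi$ be a modulus of continuity of $DN$ on $\{\frac12\leq|x|\leq2\}$. Assume that $|\nu-N|+rH+r|\tr A_N|\leq\eta$ on the part of the solution in $\{r/2<|x|<2r\}$, and that $r|A-A_N|\leq\eta$ there at the initial time. If $\eta$ is small, then
\[
r|A-A_N|\leq C\big(\eta^{1/4}+\varpi(\eta^{1/2})\big)\quad\text{on }|x|=r.
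\]
\end{lem}
\begin{proof}
Equation \eqref{imcf} is invariant under dilations, so let $r=1$. Apply Lemma \ref{Lcurv} with $\sigma=\eta^{1/2}$, $\epsilon=\eta+\sigma\varpi(\sigma)$, and $N_0$ the first order Taylor polynomial of $N$ at $x_0$. This bounds the eigenvalues of $A-A_N$ from above. The trace is $O(\eta)$, so they are also bounded from below.
\end{proof}

\subsection{Hypersurfaces close to the quadratic cone}
The density of $\bC$ is less than $2$. This follows from Crofton's formula: almost every great circle meets the link in at most four points, and an open set of great circles misses it. Fix $\Theta<2$ larger than this density, and consider the condition
\begin{equation}\tag{D}\label{D}
|\Sigma\cap B_r(y)|\leq\Theta\,\omega_nr^n\qquad\text{for all } y\in\R^{n+1},\ r\leq1.
\end{equation}
Put $\beta=\theta/6$. For a smooth closed embedded hypersurface $\Sigma$ we use two terms.
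\begin{itemize}
\item $\Sigma$ is \emph{$\epsilon$-conical} if it satisfies \eqref{D} and $|H|\leq\epsilon^2$, meets $B_{1/2}$, and has $|\phi|\leq\epsilon$ on $\Sigma\cap B_1$.
\item $\Sigma$ is \emph{modeled on $S_\lambda$}, with $\lambda\neq0$, if $\Sigma\cap B_{1/4}$ is the normal graph of a function $w$ over a domain of $S_\lambda$ containing $S_\lambda\cap B_{1/5}$, and, for one choice of the sign,
\begin{equation}\label{model}
|x|^\alpha|w|+|\phi-\lambda^{1+\alpha}|\leq|x|^{1+\alpha+\beta},\qquad|\nu\mp N|\leq\tfrac1{10}|x|^\beta.
\end{equation}
\end{itemize}
In the second case $\dist(0,\Sigma)$ is comparable to $|\lambda|$. For a rigid motion $g$ we write $\|g\|=\sup_{B_1}|g(x)-x|$.

\begin{lem}\label{Lstr}
If $\epsilon$ is small and $\Sigma$ is $\epsilon$-conical, then there are a rigid motion $g$ and $\lambda\neq0$ such that $g(\Sigma)$ is modeled on $S_\lambda$ and $\|g\|+|\lambda|^{1+\alpha}\leq C\epsilon$.
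\end{lem}

\begin{lem}\label{Lal}
Let $g(\Sigma)$ be modeled on $S_\lambda$, with $\|g\|$ and $|\lambda|$ small. Assume that $\phi\geq-|x|^{1+\alpha+\beta}$ on $\Sigma\cap B_{1/8}$. Then $\lambda>0$ and, after composing $g$ with a symmetry of the foliation,
\begin{equation}\label{align}
|g(x)-x|\leq C\lambda^{\beta/4}(\lambda+|x|)\qquad\text{for all }x.
\end{equation}
If instead $\phi\leq|x|^{1+\alpha+\beta}$ on $\Sigma\cap B_{1/8}$, then $\lambda<0$.
\end{lem}
All constants in these two lemmas depend only on $\bC$.

\section{Formal derivation of blowup speed}
This section is heuristic and is not used in the proofs. Suppose that $\Sigma_t$ is close to $S_{\lambda(t)}$ near the origin, with $\lambda(t)\downarrow0$. Its speed is then
\[
v\approx c(t)\psi_0,\qquad c(t)=-\tfrac{d}{dt}\lambda^{1+\alpha}.
\]
We compare the two sides of $v^{-2}v_t=\Delta v+|A|^2v$. Since $v\sim|x|^{-\alpha}$, the left side is negligible for $|x|^{2+2\alpha}\ll T-t$. So $\psi_0$ is the correct profile in a region much larger than $|x|\sim\lambda$.

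For $|x|^{2+2\alpha}\gg T-t$, the function $v$ has no time to change before $T$. Matching the two regions gives $c(t)\to c_*$, and $c_*>0$ because $v$ is positive. Hence $\lambda^{1+\alpha}\approx c_*(T-t)$. Since $c_*$ cannot vanish, we do not expect a sequence of higher speeds as in \cite{Ve}.

\section{Formulation}\label{sec5}
\subsection{Setting}
Fix $\epsilon$ so small that Lemma \ref{Lstr} applies, and Lemma \ref{Lal} applies to quotients of the motions it produces.

For a small fixed $\tau>0$ and $\lambda\geq0$, let $\Gamma_\lambda$ be the image of $S_\lambda\cap B_3$ under $x\mapsto x-\tau|x|^3N(x)$. Its mean curvature is $\tau L|x|^3+O(\tau^2|x|^3)$. On a leaf,
\[
L|x|^3=3|x|\,(n+|\nabla|x||^2)+|x|^3|A|^2.
\]
Hence $H$ is comparable to $|x|$ on $\Gamma_\lambda$, uniformly in $\lambda$, and $|A|\leq C/|x|$.

Take the part of $B_1$ which lies on the $U_+$ side of $\Gamma_0$. Its boundary has two mean convex faces, which meet along a convex edge. Rounding this edge in the usual way keeps $H>0$. We obtain a closed hypersurface $\Sigma_*$, which is smooth and mean convex away from $0$.

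As $\lambda\to0$, $\Gamma_\lambda\to\Gamma_0$ smoothly away from $0$. For small $\lambda>0$ we may therefore glue $\Gamma_\lambda$ to $\Sigma_*$ in $B_{1/2}\setminus B_{1/4}$ by a fixed cutoff function. The result is a smooth closed embedded hypersurface $\Sigma^\lambda$ with $0<H\leq H_1$, where $H_1$ does not depend on $\lambda$.

The density of $\Sigma_*$ is less than $\Theta$ at every point. The monotonicity formula and a finite covering give $r_0>0$ with the following property. If a closed immersed hypersurface has $|H|\leq2H_1$, and its area measure and support are close enough to those of $\Sigma_*$, then it satisfies \eqref{D} for $r\leq r_0$, counting multiplicity. In particular it is embedded.

We now dilate everything by a large fixed factor, and denote the dilated value of $\lambda$ by $\lambda_0$. This makes $r_0\geq1$, and it makes $H_1$ and $\tau$ as small as we wish. Thus there are $K,\eta>0$, independent of $\lambda_0$, with the following property. If $\lambda_0$ is small, every $\Sigma_0$ in a $C^2$ neighborhood $\mathcal U$ of $\Sigma^{\lambda_0}$ satisfies (a)--(c).
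\begin{enumerate}[(a)]
\item $K^{-1}\min(|x|,1)\leq H\leq\epsilon^2$ and $H|A|\leq K$ on $\Sigma_0$.
\item $\Sigma_0$ is modeled on $S_{\lambda_0}$. Moreover $\phi>0$, $\langle\nu,N\rangle>0$ and $\cE\leq K|x|^\beta$ on $\Sigma_0\cap B_{1/4}$.
\item If $t\leq\eta$ and $|F_t-F_0|\leq\eta$, then $\Sigma_t$ is embedded and $\epsilon$-conical.
\end{enumerate}
For (c) we use \eqref{apriori} and the fact that the area measure of $\Sigma_t$ is $e^t(F_t)_\#\mu_0$. The size of $\mathcal U$ depends on $\lambda_0$. We may assume $\eta<10^{-2}$.

\subsection{Continuity argument}
Let $\Sigma_0\in\mathcal U$. We call $t_1\in(0,T)$ \emph{admissible} if $t_1\leq\eta$ and $|F_t-F_0|\leq\eta$ for all $t\leq t_1$. Small times are admissible. In Sections \ref{sec6} and \ref{sec7} we fix an admissible $t_1$ and improve both inequalities. The constants there do not depend on $\lambda_0$, $\Sigma_0$ or $t_1$.

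For each $t\leq t_1$, Lemma \ref{Lstr} provides $g_t$ and $\lambda(t)$ such that $g_t(\Sigma_t)$ is modeled on $S_{\lambda(t)}$. For $t=0$ we take $g_0=\mathrm{id}$ and $\lambda(0)=\lambda_0$. The sign in \eqref{model} is always the upper one. To see this, follow one point of $M$ with $|F_0|=1/10$, and use the continuity of $\nu$ in $t$.

\section{In the inner region}\label{sec6}
\subsection{Choice of the center}
\begin{lem}\label{Linner}
We have $\lambda(t)>0$ for $t\leq t_1$. There are $r_1,\beta_1>0$ such that the following hold for all $t\leq t_1$, in the coordinates given by $g_{t_1}$. The origin is not in $\overline{E_t}$, the distance $d(t)$ is comparable to $\lambda(t)$, and $g_t$ satisfies \eqref{align} with $\lambda=\lambda(t)$. On $\Sigma_t\cap B_{r_1}$,
\begin{equation}\label{inner}
|\phi-\lambda(t)^{1+\alpha}|\leq C|x|^{1+\alpha+\beta_1},\qquad\cE\leq C|x|^{\beta_1}.
\end{equation}
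\end{lem}
\begin{proof}
Suppose $\lambda(t)>0$. In the coordinates $g_t$, \eqref{model} gives $\phi+|x|^{1+\alpha+\beta}\geq\lambda(t)^{1+\alpha}$ on $\Sigma_t\cap B_{1/4}$. Hence $\phi\geq-|x|^{1+\alpha+\beta}$ on $\Sigma_s\cap B_{1/8}$ for $s$ near $t$. Lemma \ref{Lal} gives $\lambda(s)>0$. The same argument applies to negative values. So the sign of $\lambda$ is locally constant, and it is positive.

From now on we use the coordinates $g_{t_1}$. At a point of $\Sigma_{t_1}$ nearest to $0$ we have $\phi>0$, and so $\langle x,N\rangle<0$. There $\nu=\pm x/|x|$ is close to $N$. Hence $\nu=-x/|x|$ and $0\notin\overline{E_{t_1}}$.

Let $x\in B_{1/4}$ satisfy $\phi(x)<-|x|^{1+\alpha+\beta}$. The same inequality holds on the segment $(0,x]$. By \eqref{model}, this segment misses $\Sigma_{t_1}$, so $x\notin\overline{E_{t_1}}$. Since $\Sigma_t\subset\overline{E_{t_1}}$, Lemma \ref{Lal} applies to every $\Sigma_t$ and gives \eqref{align}.

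In particular $d(t)$ is comparable to $\lambda(t)$, and $|g_t(x)-x|\leq C|x|^{1+\beta/4}$ on $\Sigma_t\cap B_{1/8}$. Now \eqref{model} gives the first inequality in \eqref{inner}, together with $|\nu-N|\leq C|x|^{\beta/4}$.

For $t=0$ we also use (b) and the H\"older continuity of $A_N$. They give $|x||A-A_N|\leq C|x|^{\beta\theta/4}$ on $\Sigma_0$ in the present coordinates. We have $\tr A_N=0$, and $H$ is bounded. Lemma \ref{Lcor}, with $\varpi(\sigma)=C\sigma^\theta$, gives the second inequality in \eqref{inner}.
\end{proof}

\subsection{Comparison functions}
The function $\psi_0$ need not be $C^2$ across $\bC$, so we modify it. Let $\zeta$ be a smooth function with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Put
\[
\kappa=\beta_1/4,\qquad b=\kappa\theta/2,\qquad
\psi=|x|^{-\alpha}\big(1+\zeta(\delta|x|^{-\kappa})\,e\big).
\]
Then $\psi$ is smooth away from $0$. Let $\chi$ be given by Lemma \ref{Lchi} with $\gamma=\alpha-b$. As $x\to0$, we have $\psi/\psi_0\to1$ and $\chi/\psi_0\to0$.

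\begin{lem}\label{Lbar}
After decreasing $r_1$, we have on $\Sigma_t\cap B_{r_1}$
\begin{equation}\label{bar}
|J\psi|\leq C|x|^{2b-\alpha-2},\qquad J\chi\leq-\tfrac12|x|^{b-\alpha-2}.
\end{equation}
Moreover $J(\psi-\chi)>0>J(\psi+\chi)$ and $\chi\leq\psi/2$ there.
\end{lem}
\begin{proof}
Where $\delta>2|x|^\kappa$ we have $\cL\psi=\cL\psi_0=0$. Consider the remaining region. The coefficients of $\cL$ are H\"older continuous and $\cL|x|^{-\alpha}=0$ on $\bC$. Hence $|\cL|x|^{-\alpha}|\leq C\delta^\theta|x|^{-\alpha-2}$. Along a leaf, $\delta|x|^{-\kappa}$ is a constant times a power of $|x|$. So the first part of \eqref{symb} gives the same bound for $\cL(|x|^{-\alpha}\zeta e)$. Altogether $|\cL\psi|\leq C|x|^{2b-\alpha-2}$.

The second part of \eqref{symb} gives $|D^k\psi|\leq C|x|^{-\alpha-k-2\kappa}$ for $k\leq2$. The bound for $J\psi$ follows from \eqref{JL} and \eqref{inner}, because $\beta_1-2\kappa\geq2b$.

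By \eqref{inner}, $\Sigma_t\cap B_{r_1}$ lies in the conical neighborhood of Lemma \ref{Lchi} when $r_1$ is small. The bound for $J\chi$ follows from \eqref{JL}. The last assertions hold for small $r_1$.
\end{proof}

\section{In the outer region}\label{sec7}
We keep the coordinates $g_{t_1}$. By \eqref{apriori}, \eqref{dist} and Lemma \ref{Linner},
\begin{equation}\label{time}
t_1\leq d(0)\max_{\Sigma_0}H\leq C\lambda_0.
\end{equation}

\begin{lem}\label{Lout}
If $\lambda_0$ is small, then for $t\leq t_1$
\begin{equation}\label{upper}
v\leq C(1+|x|^{-\alpha})\quad\text{on }\Sigma_t.
\end{equation}
\end{lem}
\begin{proof}
Fix a smooth function $\hat\psi>0$ on $\R^{n+1}\setminus\{0\}$, equal to $\psi-\chi$ in $B_{r_1}$ and to $1$ outside $B_{2r_1}$. On $\Sigma_0$, the distances to the old and the new origin are comparable, by \eqref{align}. So (a) and $\alpha>1$ give a constant $k_1$ with $v<k_1\hat\psi$ on $\Sigma_0$. Put
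\[
\Psi=k_1(1+k_2t)\hat\psi,
\]
where $k_2$ is chosen below. By \eqref{time}, we may assume $k_2t_1\leq1$.

Suppose that $\Psi-v$ vanishes for the first time at some point. There $J\Psi=J(\Psi-v)\leq0$. On the other hand,
\[
J\Psi=k_1\big(k_2v^{-2}\hat\psi+(1+k_2t)J\hat\psi\big).
\]
If $|x|<r_1$, this is positive by Lemma \ref{Lbar}. If $|x|\geq r_1$, then $v=\Psi\leq C$ at this point, and so $|A|\leq Cv\leq C$ by \eqref{apriori}. Hence $|J\hat\psi|\leq C$ and $v^{-2}\hat\psi\geq1/C$, with $C$ independent of $k_2$. For large $k_2$ we again get $J\Psi>0$. This contradiction proves $v<\Psi$.
\end{proof}

Put $\rho=t_1^{1/(1+\alpha)}$. Outside $B_\rho$, a point of the solution moves with speed at most $C\rho^{-\alpha}$. So it travels at most $C\rho$ before it first enters $B_\rho$, and at most $C\rho$ after it last leaves. By \eqref{time},
\[
|F_t-F_0|\leq C\lambda_0^{1/(1+\alpha)}.
\]
We fix $\lambda_0$ so small that this bound and the bound \eqref{time} are less than $\eta/2$. By continuity, every $t_1<T$ is admissible. In particular the solution stays embedded, and $T\leq C\lambda_0$.

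\section{Matching condition}\label{sec8}
Choose $t_k\to T$ such that $g_{t_k}$ converges, and use the limiting coordinates. For each $t<T$, the conclusions of Lemmas \ref{Linner}, \ref{Lbar} and \ref{Lout} pass to the limit. From now on constants may depend on the solution.

The function $d$ is decreasing. It tends to $0$, since otherwise $v$ would be bounded by \eqref{upper} and the solution would extend. Thus $\lambda(t)\to0$. Also $t\to T$ whenever $x\to0$ in $\cW$.

We have $v\geq1/\max_{\Sigma_0}H$ and $J(\psi+\chi)<0$. The maximum principle in $B_{r_1/2}$ gives $v\geq c(\psi+\chi)$ there. Together with \eqref{upper} and \eqref{dist}, this yields
\begin{equation}\label{two}
c|x|^{-\alpha}\leq v\leq C|x|^{-\alpha}\ \text{ in }\cW\cap B_{r_1/2},\qquad d(t)^{1+\alpha}\leq C(T-t).
\end{equation}

\begin{lem}\label{Llim}
The quotient $v/\psi_0$ has a limit $c_*\in(0,\infty)$ as $x\to0$ in $\cW$.
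\end{lem}
\begin{proof}
Let $m_-\leq m_+$ be the lower and the upper limit. They are positive and finite by \eqref{two}. Assume that $\omega=m_+-m_->0$. For $0<\xi<m_-$ put
\[
Z_+=(m_++\xi)(\psi-\chi)-v,\qquad Z_-=v-(m_--\xi)(\psi+\chi).
\]
If $r$ is small, then in $\cW\cap B_{4r}$ we have
\[
Z_\pm\geq0,\qquad JZ_\pm\geq0,\qquad Z_++Z_-\geq\omega\psi.
\]
Let $s_0=kr^{2+2\alpha}$. The constant $k$ is fixed below and does not depend on $r$ or $\xi$.

For $t\geq T-3s_0$ we have $\lambda(t)=O(r^2)$ by \eqref{two}. So in the annulus $r/2<|x|<3r$, each $\Sigma_t$ is a graph over $\bC$ with small gradient, and $|A|\leq C/r$. We divide lengths by $r$ and times by $r^{2+2\alpha}$. By \eqref{two}, $v^2J$ becomes a uniformly parabolic operator on an annulus of $\bC$, with coefficients bounded independently of $r$.

One of the two functions, say $Z$, is at least $c\,\omega r^{-\alpha}$ on half of the cylinder $\{r<|x|<2r\}\times(T-\frac52s_0,T-2s_0)$. The link of $\bC$ is connected. The weak Harnack inequality of Krylov and Safonov \cite[Chapter VII]{Li} therefore gives
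\begin{equation}\label{harn}
Z\geq c_k\,\omega r^{-\alpha}\qquad\text{for }|x|=r,\ T-s_0\leq t<T.
\end{equation}

To carry this bound to the origin, we use
\[
Y=\Big(1-k_0\frac{T-t}{s_0}\Big)\psi+r^{-b}\chi
\qquad\text{for }|x|\leq r,\ T-s_0\leq t<T.
\]
We fix $k_0$, independent of $r$, such that $Y\leq0$ at $t=T-s_0$. By \eqref{bar} and \eqref{two},
\[
|x|^{\alpha+2}JY\leq\frac{Ck_0}{k}\Big(\frac{|x|}r\Big)^{2+2\alpha}+Ck_0|x|^{2b}-\frac12\Big(\frac{|x|}r\Big)^{b}.
\]
This is negative if we first fix $k$ large and then take $r$ small. Also $Y\leq Cr^{-\alpha}$ on $|x|=r$. By \eqref{harn} and the maximum principle, $Z\geq c_1\omega Y$, where $c_1>0$ does not depend on $\xi$.

As $x\to0$ in $\cW$, we have $Y/\psi_0\to1$ and $\liminf Z/\psi_0=\xi$. Hence $\xi\geq c_1\omega$. This is false for small $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Lemma \ref{Llim} is (iii). By \eqref{model}, \eqref{align} and \eqref{inner}, we have $\lambda(t)^{-1}\Sigma_t\to S_+$ in $C^2_{\rm loc}$. In particular $d=(d_0+o(1))\lambda$, where $d_0=\dist(0,S_+)$.

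At the nearest point $x_t$, Euler's identity, \eqref{dist} and \eqref{inner} give
\[
(1+o(1))(1+\alpha)\lambda^{1+\alpha}=\langle x_t,\nabla\phi(x_t)\rangle=(1+o(1))\,d/\psi_0(x_t).
\]
Since $d'=-(c_*+o(1))\psi_0(x_t)$, we obtain $(d^{1+\alpha})'=-(c_*+o(1))d_0^{1+\alpha}$. Integration from $t$ to $T$ gives $\lambda(t)=(1+o(1))\Lambda(t)$. This proves (i).

We have $|A|\leq C/|x|$ in $B_{r_1}$ by \eqref{inner}. Elsewhere $|A|\leq Cv\leq C$. Together with (i), this proves (ii).

For (iv), let $r$ be small. First suppose $|y|^2\leq r$. The field $N$ is bounded and divergence free. Hence, by \eqref{inner} and \eqref{D},
\[
P(G;B_r(y))\geq\int_{\Sigma_t\cap B_r(y)}\langle N,\nu\rangle\geq P(E_t;B_r(y))-Cr^{n+\beta_1}.
\]
Next suppose $|y|^2>r$. Then $|A|\leq Cr^{-1/2}$ in $B_{\sqrt r/2}(y)$. By \eqref{D}, only one sheet of $\Sigma_t$ meets $B_r(y)$, and on this sheet $\nu$ varies by $O(r^{1/2})$. The same computation with a constant field gives an error $Cr^{n+1}$.
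\end{proof}

\section{Upper bound for the blowup speed}\label{sec9}
\begin{proof}[Proof of Theorem \ref{Thm2}]
We regard $T/2$ as the initial time. We use the standard theory of almost minimizers \cite{Ta}: compactness, density estimates, and $C^1$ convergence near regular points of the limit.

The set $E_T=\bigcup E_t$ is bounded, by comparison with spheres. It satisfies \eqref{am}, and $\Sigma_t$ converges to its boundary in the Hausdorff sense. So it suffices to prove the estimate near each boundary point of $E_T$. Take this point as the origin. Then $0\notin\overline{E_t}$ for $t<T$.

Since $n=7$, every tangent cone of $E_T$ at $0$ is smooth away from $0$. By Engelstein, Spolaor and Velichkov \cite[Corollary 1.6]{ESV}, the tangent cone $\bK=\pa U$ is unique. If $\bK$ is a hyperplane, let $N$ be its constant outer normal. Otherwise let $N$ be as in Section \ref{sec32}.

We claim that
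\begin{equation}\label{claim}
\dist(x,U)=o(|x|),\qquad|\nu-N|\to0\qquad\text{as }x\to0\text{ in }\cW.
\end{equation}
Let $x_k\in\Sigma_{t_k}$ and $x_k\to0$. Since $E_{t_k}\subset E_T$, a subsequence of $|x_k|^{-1}E_{t_k}$ converges to a perimeter minimizer contained in $U$. Its boundary contains $\lim x_k/|x_k|$. In the flat case this boundary is a hyperplane parallel to $\bK$, since a minimizer contained in a half-space is a half-space. In the other case it is $\bK$ or a leaf, by (H1). In all cases it is smooth away from $0$, with outer normal $N$. This proves \eqref{claim}.

In the flat case, Lemma \ref{Lcurv} with ${\sf B}=0$ shows that $|A|$ is bounded near $0$.

In the other case, $\tr A_N=0$ on $\overline U\setminus\{0\}$. So \eqref{claim} and Lemma \ref{Lcor} give $\cE\to0$ as $x\to0$. In particular $|A|\leq C/|x|$ near $0$. Fix $0<\gamma<2\leq\alpha(\bK)$, and take $\chi$ from Lemma \ref{Lchi}. By \eqref{JL}, $J\chi<0$ in $\cW\cap\overline{B_r}$ for some small $r$. We may assume that this ball misses the initial slice. Since $v$ is bounded below, the maximum principle gives $v\geq c|x|^{-\gamma}$ there.

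By \eqref{dist}, $d'\leq-cd^{-\gamma}$ for $t$ near $T$, and so $d(t)^{1+\gamma}\geq c(T-t)$. Near the origin we conclude that
\[
|A|\leq C/d(t)\leq C(T-t)^{-\frac1{1+\gamma}}.
\]
It remains to take $\gamma$ close to $2$.
\end{proof}

\section{Appendix}
\subsection{Proof of Lemma \ref{Lcurv}}
Put
\[
Z=\nu-N_0,\qquad\zeta=1-|x-x_0|^2/\sigma^2,\qquad k=1/(8\epsilon^2).
\]
Consider the maximum of $\zeta^2\mu\exp(k|Z|^2)$ over the part of the solution in $B_\sigma(x_0)$. Since $k|Z|^2\leq1/8$, we may assume that it is attained at a time $t>t_0$, and that $\mu\geq\sqrt\epsilon$ there.

Let $e$ be a maximizing unit vector. Extend it by parallel transport along radial geodesics and in time. Put $f=A(e,e)-\langle{\sf B}e,e\rangle$. Then $\log f+2\log\zeta+k|Z|^2$ has a maximum at the same point, and $f=\mu$ there. All computations below are made at this point.

As a vector in $\R^{n+1}$, $e$ satisfies
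\[
\pa_te=-v^2(\nabla_eH)\nu,\qquad\Delta e=-(\nabla_eH)\nu-A^2e.
\]
Thus $\Box e=A^2e$, and $|\Box\langle{\sf B}e,e\rangle|\leq C|A|^2$. Since $H>0$, we have $|A|\leq C(1+\mu)$. So \eqref{evol} gives
\[
\Box f\leq C(1+\mu)^3,\qquad|\Box Z|\leq C(1+\mu)^2,\qquad
\Box\log\zeta+|\nabla\log\zeta|^2\leq\frac{C}{\sigma^2\zeta^2}.
\]
The first order condition and the choice of $k$ give
\[
|\nabla\log f|^2\leq8|\nabla\log\zeta|^2+k|\nabla Z|^2.
\]
Also $|\nabla Z|\geq\langle\nabla_eZ,e\rangle=\mu$. We now use
\[
\Box\log f=\Box f/f+|\nabla\log f|^2,\qquad\Box|Z|^2=2\langle Z,\Box Z\rangle-2|\nabla Z|^2,
\]
and obtain
\[
0\leq\frac{C(1+\mu)^3}{\mu}+\frac{C}{\sigma^2\zeta^2}+\frac{C(1+\mu)^2}{\epsilon}-\frac{\mu^2}{8\epsilon^2}.
\]
Since $\mu\geq\sqrt\epsilon$, this implies $\mu^2\leq C\epsilon(1+\mu)^2+C\epsilon^2(\sigma\zeta)^{-2}$. For small $\epsilon_0$ we get $\zeta\mu\leq C(\sqrt\epsilon+\epsilon/\sigma)$, which proves the lemma. \qed

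\subsection{Proof of Lemma \ref{Lstr}}
\emph{Step 1 (compactness).} Let $\Sigma_k$ satisfy \eqref{D} and meet $B_{1/2}$. Assume that $\sup|H|\to0$, and that $\phi\to c$ uniformly on $\Sigma_k\cap B_1$. A subsequence converges in $B_1$ to a stationary integral varifold supported in $\{\phi=c\}$. It is nonzero by the monotonicity formula, and its density is less than $2$.

The set $\{\phi=c\}\cap B_1\setminus\{0\}$ is connected. For $c\neq0$, this holds because $|x|^2$ is subharmonic on a leaf, and hence increases along its profile curve. By the constancy theorem, the limit is this set with multiplicity one. By Allard's theorem \cite{Al}, the convergence holds in $C^{1,1/2}_{\rm loc}(B_1\setminus\{0\})$.

\medskip\noindent
\emph{Step 2 (maximum principle).} Let $|H|\leq h$ on $\Sigma$, where $h>0$ and $hr$ is small. We claim that
\begin{equation}\label{mp}
\max_{\Sigma\cap\overline{B_r}}(\pm\phi)\leq\max_{\Sigma\cap\pa B_r}(\pm\phi)+Chr^{2+\alpha}.
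\end{equation}
We treat the upper sign; the other is symmetric. The map $\Phi(x)=x+h|x|^2N(x)$ is a $C^1$ diffeomorphism on $B_{2r}$. The function $\tilde\phi=\phi\circ\Phi^{-1}$ satisfies $|\tilde\phi-\phi|\leq Ch|x|^{2+\alpha}$. Its level sets are smooth away from $0$. With respect to the normal close to $N$, they have mean curvature
\[
-hL|x|^2+O(h^2|x|)\leq-nh.
\]
At an interior maximum point $y\neq0$ of $\tilde\phi|_\Sigma$, the hypersurface $\Sigma$ would touch a level set from the side to which this normal points. This forces $|H|\geq nh$, which is impossible.

If $y=0$, then $\phi\leq0$ on the tangent plane of $\Sigma$ at $0$. This is also impossible, because the quadratic form defining $\bC$ has at least two eigenvalues of each sign. So \eqref{mp} holds.

\medskip\noindent
\emph{Step 3 (decay).} There are $\vartheta,\epsilon_1\in(0,\frac18)$ with the following property. Let $\Sigma$ satisfy \eqref{D} and meet $B_{1/2}$. Assume that
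\[
|\phi-c|\leq\varrho\ \text{ on }\Sigma\cap B_1,\qquad|H|\leq\epsilon_1\varrho,\qquad0<\varrho\leq\epsilon_1,\qquad|c|\leq\epsilon_1.
\]
Then there are $g$ and $c'$ with $\|g\|+|c'-c|\leq C\varrho$, such that $g(\Sigma)$ meets $B_{\vartheta/2}$ and
\[
|\phi-c'|\leq\vartheta^{1+\alpha+\theta/2}\varrho\quad\text{on }g(\Sigma)\cap B_\vartheta.
\]

Suppose that this fails for $\Sigma_k,c_k,\varrho_k$ with $\epsilon_1=1/k$. By Step 1, $\Sigma_k\to\bC$. On compact subsets of $B_1\setminus\{0\}$, $\Sigma_k$ is the graph of a function $w_k=O(\varrho_k)$ over the leaf $\{\phi=c_k\}$, in the direction $N$. This leaf is minimal. So $w_k$ solves a linear elliptic equation with right-hand side $o(\varrho_k)$, whose coefficients converge locally uniformly to those of $L$ on $\bC$.

By interior $W^{2,m}$ estimates with $m>n$, a subsequence of $w_k/\varrho_k$ converges in $C^1_{\rm loc}$ to a Jacobi field $w$. Moreover $(\phi-c_k)/\varrho_k\to-r^\alpha w$ along $\Sigma_k$, so $|w|\leq r^{-\alpha}$.

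Take $c_0,b,{\sf R}$ from (Q2), and put
\[
g_k(x)=\exp(-\varrho_k{\sf R})x-\varrho_kb,\qquad c_k'=c_k-c_0\varrho_k.
\]
Since $\phi$ is $C^1$ and $\nabla\phi=-r^\alpha N$ on $\bC$, we get
\[
|\phi-c_k'|\leq(C\vartheta^{1+\alpha+\theta}+o(1))\varrho_k\quad\text{on }g_k(\Sigma_k)\cap\pa B_\vartheta.
\]
By \eqref{mp}, the same bound holds in $B_\vartheta$. Also $g_k(\Sigma_k)$ meets $B_{\vartheta/2}$ for large $k$. If $\vartheta$ was fixed with $C\vartheta^{\theta/2}<1/2$, this is a contradiction.

\medskip\noindent
\emph{Step 4 (iteration).} Let $\epsilon\ll\epsilon_1$, $\rho_j=\vartheta^j$ and $c_0=0$. We apply Step 3 at the scales $\rho_j$, with $\varrho=\epsilon\rho_j^{\theta/2}$, as long as $|c_j|\leq\epsilon_1\rho_j^{1+\alpha}$. The condition on $H$ is preserved, since $\rho_j\epsilon^2\leq\epsilon_1\epsilon\rho_j^{\theta/2}$. In the $j$th coordinates, $\Sigma$ meets $B_{\rho_j/2}$, and
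\[
|\phi-c_j|\leq\epsilon\rho_j^{1+\alpha+\theta/2}\ \text{ on }\Sigma\cap B_{\rho_j},\qquad
|c_{j+1}-c_j|\leq C\epsilon\rho_j^{1+\alpha+\theta/2}.
\]
The next change of coordinates moves points of $B_{\rho_j}$ by at most $C\epsilon\rho_j^{1+\theta/2}$.

If the iteration never stopped, $\Sigma$ would contain the origin of the limiting coordinates, with $\phi=o(|x|^{1+\alpha})$ on $\Sigma$. Its tangent plane would then lie in $\bC$, which is impossible. So the iteration stops at some $j=l$.

Put $\lambda^{1+\alpha}=c_l$ and use the $l$th coordinates. Then $|\lambda|$ is comparable to $\rho_l$, and $|x|\geq c\rho_l$ on $\Sigma$. Summing the geometric series gives $\|g\|+|\lambda|^{1+\alpha}\leq C\epsilon$ and
\[
|\phi-\lambda^{1+\alpha}|\leq C\epsilon|x|^{1+\alpha+\theta/2}\quad\text{on }\Sigma\cap B_{1/2}.
\]
For small $\epsilon$, Step 1 applies at every scale between $\rho_l$ and $1/2$. It shows that $\Sigma\cap B_{1/4}$ is a normal graph over $S_\lambda$ with bounded scale-invariant $C^{1,1/2}$ norm. The height is at most $C\epsilon|x|^{1+\theta/2}$. By interpolation, $|\nu\mp N|\leq C\epsilon^{1/3}|x|^{\theta/6}$. This proves \eqref{model}. \qed

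\subsection{Proof of Lemma \ref{Lal}}
After composing $g$ with an element of $SO(p+1)\times SO(q+1)$, we can write $g^{-1}(z)=a+\exp({\sf R})z$. Here ${\sf R}$ is small and skew-symmetric, and it exchanges $\R^{p+1}$ and $\R^{q+1}$. For $C|\lambda|\leq R\leq1/20$ put $m=|a|/R+|{\sf R}|$.

Let $z\in\bC$ with $|z|=R$. By (Q1) and \eqref{model}, $\Sigma$ has a point within $CR\big((|\lambda|/R)^{1+\alpha}+R^\beta\big)$ of $g^{-1}(z)$. If $m\leq1/2$, the hypothesis therefore gives
\[
\phi(g^{-1}(z))\geq-CR^{1+\alpha}\big((|\lambda|/R)^{1+\alpha}+R^\beta\big).
\]
On the other hand, as $m\to0$,
\[
\phi(g^{-1}(z))=-R^\alpha\langle a+{\sf R}z,N(z)\rangle+o(m)R^{1+\alpha}.
\]
On the link $S^p\times S^q$, the function $\langle a,N\rangle$ is linear, and $\langle{\sf R}z,N\rangle$ is bilinear in the two factors. Their sum has mean zero, and it vanishes identically only if $a=0$ and ${\sf R}=0$. So its maximum is at least $cmR$. Hence there is $m_0>0$ such that
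\begin{equation}\label{mR}
m\leq m_0\quad\Longrightarrow\quad m\leq C\big((|\lambda|/R)^{1+\alpha}+R^\beta\big).
\end{equation}

We may assume $|{\sf R}|\leq m_0/2$. If $2|a|/m_0\geq C|\lambda|$, we apply \eqref{mR} with $R=2|a|/m_0$. Then $m\geq m_0/2$ and $R^\beta$ is small, so $R\leq C|\lambda|$. In either case $|a|\leq C|\lambda|$.

We can now apply \eqref{mR} with $R=|\lambda|^{1-\beta/4}$. Since $\alpha>1$ and $\beta<1$, we get
\[
|a|/|\lambda|+|{\sf R}|\leq C|\lambda|^{\beta/4}.
\]
This is \eqref{align}, with $|\lambda|$ in place of $\lambda$. It follows that $\Sigma$ has a point with $|x|\leq C|\lambda|$ at which $\phi=\lambda^{1+\alpha}+O(|\lambda|^{1+\alpha+\beta/4})$. For small $|\lambda|$, the hypothesis forces $\lambda>0$. The last assertion follows by exchanging $U_+$ and $U_-$. \qed

\end{document}
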